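# Period theorem and Galois images of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a polynomial open image theorem for every abelian variety over a number field. The adelic Galois image contains a congruence subgroup of the semisimple part of the monodromy, and the level of this subgroup is bounded by a power of the degree of the field times the Faltings height. There is no hypothesis on the endomorphisms, the monodromy or the reduction, and no auxiliary prime. We also prove, with a bound of the same shape, Tate's property with finite coefficients in every codimension. The proofs combine the period theorem, invariant theory and the recent quasi-Riemann hypothesis.

*MSC 2020:* 11G10 (11F80, 11J95, 14K15). *Keywords:* period theorem, open image theorem, Mumford–Tate group, Tate classes, Frobenius tori.

## 1. Introduction

The period theorem of Masser and Wüstholz [MW1] yields, through the isogeny estimates, a polynomial form of Faltings's theorem on the endomorphisms of a Tate module. The aim of this text is to pass from endomorphisms to the whole Galois representation. We first recall what is known, then state our results and describe the tools.

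Throughout, $A$ is an abelian variety of dimension $g\ge1$ over a number field $k$, and $h_F(A)$ is its stable Faltings height. We put
$$n=2g,\qquad D=[k:\mathbf Q],\qquad \Lambda=2D\max(1,h_F(A)).$$
The letter $c$ denotes a positive number that depends only on $g$ and may change from one occurrence to the next.

Let $T_\ell$ be the $\ell$-adic Tate module and $V_\ell=T_\ell\otimes\mathbf Q_\ell$. Let $\Gamma\subset\prod_\ell \mathrm{GL}(T_\ell)$ be the image of $\mathrm{Gal}(\bar k/k)$. We write $\Gamma_\ell$ and $\Gamma_S$ for its projections to one prime and to a finite set $S$ of primes. Let $G_\ell$ be the identity component of the Zariski closure of $\Gamma_\ell$, and let $G'_\ell$ be its derived group. Put
$$U_\ell=G_\ell(\mathbf Q_\ell)\cap\mathrm{GL}(T_\ell),\qquad U'_\ell=U_\ell\cap G'_\ell(\mathbf Q_\ell),\qquad U_S=\prod_{\ell\in S}U_\ell .$$
Finally, let $U_\ell^+$ be the closed subgroup of $U'_\ell$ generated by its pro-$\ell$ subgroups. For example, if $A$ is principally polarised and $G_\ell=\mathrm{GSp}_{2g}$, then $U_\ell^+=\mathrm{Sp}_{2g}(\mathbf Z_\ell)$.

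In 1993, Masser and Wüstholz [MW2] proved that the mod $\ell$ image of an elliptic curve without complex multiplication contains $\mathrm{SL}_2(\mathbf F_\ell)$ as soon as $\ell>\Lambda^c$. After Gaudron and Rémond [GR1] had made the period theorem explicit, Lombardo [Lo1] bounded the adelic index of such a curve by an explicit $\Lambda^c$; see [BFL] for a much smaller exponent over $\mathbf Q$. Related results exist for products of elliptic curves, abelian surfaces and varieties of $\mathrm{GL}_2$-type [Lo2, Lo3, GL2]. These proofs rely on the short list of subgroups of a group of small rank. In general $G_\ell$ has proper subgroups with the same commutant, and isogeny estimates do not see them.

For an arbitrary $A$, Wintenberger [Wi] showed that $\Gamma_\ell\supset U_\ell^+$ for large $\ell$, without a bound. The closest result to ours is the following.

**Theorem (Zywina, 2019 [Zy]).** *Suppose that $\Gamma_\ell\subset U_\ell$ for all $\ell$. Let $\mathfrak q$ be a prime of good reduction whose Frobenius eigenvalues generate a free abelian group of the same rank as $G_\ell$. Then $[U_\ell:\Gamma_\ell]\le c$ for all $\ell>(\Lambda\,\mathrm N\mathfrak q)^c$.*

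Zywina also bounds $\mathrm N\mathfrak q$ under the generalised Riemann hypothesis. His theorem concerns one large prime at a time. Our main result treats all primes at once.

**Theorem 1.1.** *There is an integer $m$ with $1\le m\le\Lambda^c$ such that*
$$\Gamma\supset\Big\{u\in\prod_\ell U_\ell^+\ ;\ u\equiv1\bmod m\Big\}.$$
*Moreover, for every finite set $S$ of primes,*
$$[U_S:\Gamma_S\cap U_S]\le c^{|S|}\Lambda^c .$$

In particular $[U_\ell:\Gamma_\ell\cap U_\ell]\le\Lambda^c$ for every $\ell$. The factor $c^{|S|}$ cannot be omitted, since $\Gamma$ need not be open in $\prod U_\ell$ (see [CM]). If $A$ is principally polarised and all the $G_\ell$ equal $\mathrm{GSp}_{2g}$, the first assertion gives $[\mathrm{GSp}_{2g}(\widehat{\mathbf Z}):\Gamma]\le\Lambda^c$.

The isogeny theorem can be read as a statement about Galois-invariant classes in $H^2$ with finite coefficients. Here is its extension to every codimension.

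**Theorem 1.2.** *There is an integer $m$ with $1\le m\le\Lambda^c$ and the following property. For all $i\ge0$ and $N\ge1$, and every Galois-invariant class $x\in H^{2i}(A_{\bar k},\mathbf Z/N(i))$, the class $mx$ is the reduction of a Galois-invariant class in $H^{2i}(A_{\bar k},\widehat{\mathbf Z}(i))$.*

The Mumford–Tate conjecture, which is the subject of the recent preprint [OA2], identifies $G_\ell$ with the Mumford–Tate group over $\mathbf Q_\ell$. We do not use it. With it, Theorem 1.1 becomes a polynomial form of the integral Mumford–Tate conjecture, and the class $mx$ in Theorem 1.2 is the reduction of an integral Hodge class.

As an application, we obtain uniform versions of two theorems of Serre. Let $\omega(N)$ be the number of prime factors of $N$.

**Corollary 1.3.** (1) *A point of order $N$ of $A(\bar k)$ has degree at least $c^{-\omega(N)}\Lambda^{-c}N$ over $k$.*

(2) *There is an integer $a$ with $1\le a\le\Lambda^c$ such that $\Gamma$ contains the homothety $\lambda^a$ for every $\lambda\in\widehat{\mathbf Z}^\times$.*

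The classical transcendence bounds for torsion points, which are also polynomial in the height, give (1) with essentially $N^{1/g}$ in place of $N$.

We use one very recent theorem. It is due to OpenAI [OA1] for Dirichlet characters, and it is extended to number fields in the preprints [Ax, Li].

**Theorem Q (quasi-Riemann hypothesis).** *There is an absolute constant $\theta<1$ such that no Hecke $L$-function of a character of finite order, over any number field, vanishes for $\mathrm{Re}\,z>\theta$.*

It enters only in the appendix. We make no attempt to compute $c$, and we do not remove the height from the bounds. For elliptic curves, a bound for the exceptional primes that depends only on $D$ has been announced by Alpöge, without proofs (see [Tu, §1.4]).

Let us now review the ingredients. The period theorem bounds the discriminant of the order spanned by $\Gamma$ in $\mathrm{End}(V_\ell)$. A result of this kind, and the idea of its proof, are due to Gaudron and Rémond [GR2]. Next we need one sufficiently generic Frobenius element of small norm. We find it by the argument that Zywina [Zy] uses under the generalised Riemann hypothesis, after descending to a field of small discriminant.

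The central step is Proposition 6.2. It shows that these two pieces of information control the order spanned by $\Gamma$ in any other representation, at every prime and to every depth. The proof applies the Nullstellensatz to conjugation invariants of tuples, so it needs no integral model of $G_\ell$. Related uses of the Nullstellensatz and of such invariants appear in [Br] and [RY]. We collect the primes by a device of Masser [Ma]. The return from orders to groups uses the theory of Nori [No], as in [Wi], and an independence argument modelled on that of Serre [Se3].

## 2. Preliminaries

### 2.1. Monodromy groups

Suppose that $A[12]\subset A(k)$. Then $A$ is semistable and all its endomorphisms are defined over $k$. The eigenvalues of an element of $\Gamma_3$ generate a torsion-free group, so the Zariski closure of $\Gamma_3$ is connected. By [Se1], the same then holds for every $\ell$. By Faltings [Fa], $G_\ell$ is reductive and its commutant is $\mathrm{End}(A)\otimes\mathbf Q_\ell$. By a theorem of Bogomolov, $G_\ell$ contains the homotheties.

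**Lemma 2.1.** *There is a finite set, depending only on $g$, of split connected reductive subgroups of $\mathrm{GL}_{n,\mathbf Q}$ such that each $G_\ell$ is conjugate over $\overline{\mathbf Q}_\ell$ to one of them.*

*Proof.* By [Se1], some Frobenius element, at a prime $\mathfrak p$ above $p$, generates a dense subgroup of a maximal torus. Let $\alpha_1,\dots,\alpha_n$ be its eigenvalues. These are Weil numbers. By Kronecker's theorem, $\prod\alpha_i^{a_i}$ is therefore a root of unity exactly when $\sum a_iw(\alpha_i)=0$ for all valuations $w$ above $p$. The numbers $w(\alpha_i)/w(\mathrm N\mathfrak p)$ are Newton slopes, so they lie in $[0,1]$ and have denominator at most $n$. This leaves finitely many possibilities for the diagonalised torus.

Let $\chi_1,\dots,\chi_n$ be its weights on $V_\ell$. The roots are among the $\chi_i-\chi_j$, and the invariant form $\sum\chi_i^2$ determines the coroots. A reductive group is determined by its root datum, and a representation by its weights. ∎

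### 2.2. Discriminants

Let $\Delta\subset G_\ell(\mathbf Q_\ell)$ be a compact Zariski dense subgroup, and let $W$ be a representation of $G_\ell$ over $\mathbf Q_\ell$. The image of $G_\ell$ spans a semisimple algebra $\mathcal A_W\subset\mathrm{End}(W)$, of dimension $N_W$ say. The $\mathbf Z_\ell$-span $R$ of $\Delta$ is an order of $\mathcal A_W$. Put
$$\mathrm{Gr}_W(x_1,\dots,x_{N_W})=\det\big(\mathrm{tr}_W(x_ix_j)\big).$$
Let $\delta_W(\Delta)\in\mathbf N$ be the valuation of $\mathrm{Gr}_W$ on a basis of $R$. On any tuple of elements of $\Delta$, the valuation of $\mathrm{Gr}_W$ is at least $\delta_W(\Delta)$. Shrinking $\Delta$ can only increase $\delta_W$. We abbreviate $\delta_{V_\ell}$ to $\delta_V$ and $\delta_{\mathrm{End}(V_\ell)}$ to $\delta_{\mathrm{End}}$.

Write $\delta=\delta_W(\Delta)$. An order $\mathcal O\supset R$ lies in the dual lattice of $R$, which contains $R$ with index $\ell^\delta$. Hence
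$$\ell^{\delta}\mathcal O\subset R.\tag{1}$$
In particular $\ell^\delta\varepsilon\in R$ for every central idempotent $\varepsilon$ of $\mathcal A_W$.

Suppose that $W$ has a nonzero invariant vector. The action on this vector defines the *augmentation* $R\to\mathbf Z_\ell$, which sends $\Delta$ to $1$. If a vector in a subquotient of a stable lattice is fixed by $\Delta$, then $R$ acts on it through the augmentation. We write $\varepsilon_0$ for the central idempotent that projects $W$ onto its invariants.

### 2.3. Powers

By Jordan's theorem, a finite linear group of degree at most $n^2$, of order prime to the characteristic, has a normal abelian subgroup of index at most $c$. We fix $e_0=e_0(g)$ such that the $e_0$-th powers in such a group always lie in that subgroup. For a group $\Delta$, we write $\Delta^e$ for the subgroup generated by the $e$-th powers, and we take its closure when $\Delta$ is profinite.

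**Lemma 2.2.** *For a closed subgroup $\Delta$ of $\mathrm{GL}_n(\mathbf Z_\ell)$, the index $[\Delta:\Delta^e]$ is bounded in terms of $n$ and $e$.*

*Proof.* Suppose that $\ell\nmid e$. Then $\Delta/\Delta^e$ is a quotient, of order prime to $\ell$, of the reduction of $\Delta$ modulo $\ell$. Take a minimal subgroup of this reduction that maps onto the quotient. The kernel lies in its Frattini subgroup, so its order is prime to $\ell$. It thus has an abelian subgroup of bounded index, which is diagonalisable and so is generated by $n$ elements. This bounds the order of a quotient of exponent dividing $e$.

Suppose now that $a=v_\ell(e)\ge1$. For $j\ge2$, let $\Delta_j$ be the kernel of reduction modulo $\ell^j$, and let $d_j\le n^2$ be the dimension of $\Delta_j/\Delta_{j+1}$. Put $d_j=0$ for $j<2$. The $e$-th power map embeds $\Delta_j/\Delta_{j+1}$ in $\Delta_{j+a}/\Delta_{j+a+1}$. The partial sums of $\sum(d_j-d_{j-a})$ are at most $an^2$, so $[\Delta_2:\Delta_2\cap\Delta^e]\le\ell^{an^2}$. Finally $[\Delta:\Delta_2]\le\ell^{2n^2}$. ∎

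### 2.4. Ramification

Let $L/K$ be an extension of number fields that is unramified outside the divisors of an integer $s\ge2$. Hensel's bound for the different [Se2, §1] gives
$$\log|\mathrm{disc}\,L|\le[L:K]\log|\mathrm{disc}\,K|+[L:\mathbf Q]\,(1+2\log[L:K])\log s.\tag{2}$$

## 3. Around the period theorem

We recall three statements from [GR1] (Theorems 1.1 and 1.3, and §2.3). Let $(B,L)$ be a polarised abelian variety over $k$, of dimension bounded in terms of $g$. Fix an embedding $k\subset\mathbf C$, and measure periods with the Riemann form of $L$.

* *Matrix lemma.* Every period $\omega\neq0$ satisfies $\|\omega\|^{-2}\le cD\max(1,h_F(B),\log\deg_LB)$.
* *Period theorem.* If a period $\omega$ is tangent to no proper abelian subvariety of $B_{\mathbf C}$, then
$$(\deg_LB)^{1/\dim B}\le cD\|\omega\|^2\max\big(1,h_F(B),\log(D\|\omega\|^2)\big).$$
* *Heights.* An abelian subvariety $B'$ satisfies $h_F(B')\le h_F(B)+c\log(2\deg_LB')$. An isogeny $\varphi$ changes the height by at most $\frac12\log\deg\varphi$.

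**Proposition 3.1.** *If $A$ is principally polarised and $A[12]\subset A(k)$, then $\prod_\ell\ell^{\delta_V(\Gamma_\ell)}\le\Lambda^c$.*

*Proof.* Let $\Omega$ be the period lattice of $A$. It has covolume $1$, and its minimum is at least $\Lambda^{-c}$ by the matrix lemma. A Minkowski reduced basis $\omega_1,\dots,\omega_n$ and its dual basis therefore have norms at most $\Lambda^c$.

Use this basis to identify $X=\mathrm{Hom}(\Omega,A)$ with $A^n$, and give $X$ the product polarisation. Its period lattice is $\mathrm{End}(\Omega)$, with norm $\|x\|^2=\sum\|x\omega_i\|^2$. Hence
$$\|\mathrm{id}\|\le\Lambda^c,\qquad|\mathrm{tr}(xy)|\le\Lambda^c\|x\|\|y\|\quad(x,y\in\mathrm{End}(\Omega)\otimes\mathbf R).\tag{3}$$
The Galois group acts on $T_\ell X=\mathrm{End}(T_\ell)$ by left multiplication.

Let $\Xi\subset\mathrm{End}(\Omega)$ be the commutant of $\mathrm{End}(A)$. It is the period lattice of an abelian subvariety $X'$ of $X$ defined over $k$, namely the identity component of $\mathrm{Hom}_{\mathrm{End}(A)}(\Omega,A)$. The period $\mathrm{id}$ is tangent to no proper abelian subvariety of $X'$. Indeed, a homomorphism $X\to A$ has the form $x\mapsto\sum a_ix(\omega_i)$ with $a_i\in\mathrm{End}(A)$. If it kills the period $\mathrm{id}$, then $\sum a_ix\omega_i=x\sum a_i\omega_i=0$ for all $x\in\Xi$, so it kills $X'$.

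By Faltings's theorem, the span $R_\ell$ of $\Gamma_\ell$ has finite index in $\Xi\otimes\mathbf Z_\ell$. Let $S$ be a finite set of primes. Let $R\subset\Xi$ be the lattice whose completion is $R_\ell$ for $\ell\in S$ and $\Xi\otimes\mathbf Z_\ell$ otherwise. These completions are stable under Galois. So $R$ is the period lattice of an abelian variety $Y$ over $k$, equipped with an isogeny $Y\to X'$ of degree $[\Xi:R]$.

Pull the polarisation back to $Y$. Then $\deg Y=[\Xi:R]\deg X'$ and $h_F(Y)\le c(\Lambda+\log\deg Y)$. Since $\mathrm{id}\in R$, the period theorem gives
$$(\deg Y)^{1/\dim Y}\le\Lambda^c(1+\log\deg Y),$$
and so $\deg Y\le\Lambda^c$. The covolume of $R$ is $\deg Y/(\dim Y)!$. By (3), the discriminant of the trace form on $R$ is thus at most $\Lambda^c$ in absolute value. It is a nonzero integer, and it is divisible by $\prod_{\ell\in S}\ell^{\delta_V(\Gamma_\ell)}$. As $S$ is arbitrary, the result follows. ∎

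## 4. Galois orders

### 4.1. Key theorem

We consider the following representations of $G_\ell$:
$$\mathrm{End}(V_\ell)\qquad\text{and}\qquad H^{2i}(A_{\bar k},\mathbf Q_\ell(i))\oplus\mathbf Q_\ell\quad(0\le i\le g).\tag{4}$$
The Tate twist corresponds to the unique character of $G_\ell$ whose $g$-th power is the determinant. So these representations are defined over $\mathbf Q$ for the groups of Lemma 2.1 that occur.

**Theorem 4.1.** *There is a multiple $e$ of $e_0$, depending only on $g$, with the following property. If $A$ is principally polarised and $A[12]\subset A(k)$, then for each $W$ in the list (4),*
$$\prod_\ell\ell^{\delta_W(\Gamma_\ell^e)}\le\Lambda^c .$$

### 4.2. First reductions

In proving the results of the introduction, we may assume the two hypotheses of Theorem 4.1.

By Zarhin's trick, $B=(A\times\widehat A)^4$ has a principal polarisation, and $h_F(B)=8h_F(A)$. The cohomology of $A$ is a direct summand of that of $B$. Also $T_\ell B=T_\ell^4\oplus T_\ell^\vee(1)^4$. Projection to the first factor therefore identifies the groups $\Gamma$, $G_\ell$, $U_\ell$ and $U_\ell^+$ of $B$ with those of $A$. It respects homotheties, and it respects congruences in $U_\ell^+$. So we may replace $A$ by $B$.

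Adjoining the $12$-torsion gives a Galois extension $k'/k$ of degree at most $c$, and it shrinks $\Gamma$. For Theorem 1.2, if a class invariant over $k'$ lifts $mx$, then the sum of its conjugates lifts $[k':k]mx$.

*From now on, $A$ is principally polarised and $A[12]\subset A(k)$.*

### 4.3. Strategy

Over a field of characteristic zero, a connected reductive subgroup of $G$ with the same commutant and the same rank is equal to $G$. Each of the two hypotheses can be certified by the nonvanishing of a conjugation invariant function of finitely many group elements, and so can the conclusion. The Nullstellensatz turns this implication into an identity over $\mathbf Q$, and hence into an inequality between $\ell$-adic valuations. Proposition 3.1 bounds the certificate for the commutant. The next section bounds the certificate for the rank.

## 5. Prelude: a small generic Frobenius element

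### 5.1. Generic elements

Let $G\subset\mathrm{GL}_n$ be connected reductive, and let $\chi_1,\dots,\chi_n$ be the weights of a maximal torus. Fix an integer $b\ge1$. It will be chosen in §6 in terms of $g$ alone. Let $\nu$ be the number of $a\in\{-b,\dots,b\}^n$ for which $\chi^a=\prod\chi_i^{a_i}$ is trivial. For $\gamma\in G$ with eigenvalues $\alpha_1,\dots,\alpha_n$, put
$$Q_\gamma(X)=\prod_{a\in\{-b,\dots,b\}^n}(X-\alpha^a),\qquad F(\gamma)=(\det\gamma)^{b(2b+1)^n}\,\frac{Q_\gamma^{(\nu)}(1)}{\nu!}.$$
Then $F$ is a polynomial with integer coefficients in the coefficients of the characteristic polynomial. We have $F(\gamma)\ne0$ exactly when the semisimple part of $\gamma$, conjugated into the torus, lies in the kernel of no nontrivial $\chi^a$ with $\max|a_i|\le b$.

Take $G=G_\ell$. By Chebotarev's theorem, $\nu$ is the least multiplicity of the root $1$ of $Q_\gamma$ as $\gamma$ runs over the Frobenius elements outside any given finite set of primes. So $\nu$ and $F$ do not depend on $\ell$.

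### 5.2. Descent

**Lemma 5.1.** *The variety $A$ and its $12$-torsion points descend to a subfield $k_0$ of $k$ with the following property. If $s_0$ is $2$ times the product of the rational primes below the places of bad reduction over $k_0$, then $\log|\mathrm{disc}\,k_0|+\log s_0\le\Lambda^c$.*

*Proof.* Principally polarised abelian varieties with a basis of their $12$-torsion have a fine moduli space over $\mathbf Q$. Let $k_0$ be the residue field of the point defined by $A$. In a fixed embedding by modular forms, this point has Weil height at most $c\max(1,h_F(A))$, by Faltings's comparison of heights [FC, V.4]. Some integer combination of its affine coordinates, with coefficients at most $D^2$, generates $k_0$. The discriminant of its minimal polynomial gives $\log|\mathrm{disc}\,k_0|\le\Lambda^c$.

The model over $k_0$ is semistable. For such a variety, the sum of $\log\mathrm N\mathfrak p$ over the bad places is at most $cD\max(1,h_F(A))$ by [Pa, Theorem 1.1]. ∎

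### 5.3. Choice of the prime

**Proposition 5.2.** *Let $S$ be a finite set of primes, with product $s$. There are $\gamma\in\Gamma_S$ and a nonzero integer $f$ such that $|f|\le(\Lambda\log3s)^c$ and $F(\gamma_\ell)=f$ for all $\ell\in S$.*

*Proof.* Let $k_1=k\cap k_0(A[s^\infty])$. The Galois group of $k_1$ has the same image $\Gamma_S$ as that of $k$. The extension $k_1/k_0$ has degree at most $D$ and is unramified outside $ss_0$. So (2) gives $\log|\mathrm{disc}\,k_1|\le\Lambda^c\log3s$.

For a prime $\mathfrak p\nmid ss_0$ of $k_1$, let $F(\mathfrak p)\in\mathbf Z$ be the value of $F$ at its Frobenius element. By the Weil bounds, $|F(\mathfrak p)|\le(\mathrm N\mathfrak p)^c$. By Chebotarev's theorem, some $F(\mathfrak p)$ is nonzero. Choose such a $\mathfrak p$ of least norm $x$.

There is a prime number $q\le c\log3x$ that does not divide $xF(\mathfrak p)$. The field $L=k_1(A[q])$ has degree at most $Dq^{n^2}$. It is unramified over $k_1$ outside $qs_0$, and in particular at $\mathfrak p$. By (2) and Proposition 8.1, there is a prime $\mathfrak p'\nmid qss_0$ of $k_1$ that has the same Frobenius class in $L$ as $\mathfrak p$ and satisfies $\mathrm N\mathfrak p'\le(q\Lambda\log3s)^c$. Then $F(\mathfrak p')\equiv F(\mathfrak p)\not\equiv0\bmod q$. By the minimality of $x$,
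$$x\le(\Lambda\log3s\cdot\log3x)^c .$$
Hence $x\le(\Lambda\log3s)^c$. We take for $\gamma$ a Frobenius element at $\mathfrak p$. ∎

## 6. Proof of the key theorem

### 6.1. A generation criterion

Let $G\subset\mathrm{GL}(V)$ be one of the groups of Lemma 2.1, and let $W$ be one of the representations (4).

**Lemma 6.1.** *There are a multiple $e$ of $e_0$ and an integer $b$, depending only on $g$, with the following property. Let $\Delta$ be a subgroup of $G(\overline{\mathbf Q})$ that contains an element $\gamma_0$ with $F(\gamma_0)\ne0$. If $\Delta^e$ spans $\mathcal A_V$, then $\Delta^e$ spans $\mathcal A_W$.*

*Proof.* We work over $\overline{\mathbf Q}$. Let $Z$ be the connected centre of $G$. Let $e_1$ be a common multiple of the indices $[Z(G):Z]$ over our finite set of groups, and put $e=n!^2e_0e_1$.

The Zariski closure $\overline\Delta$ acts semisimply on $V$, so its identity component is reductive. Let $H$ be the derived group of that component, and let $C$ be the centraliser of $H$ in $\overline\Delta$. The order of the outer automorphism group of $H$ divides $n!$, so the $n!$-th powers of $\overline\Delta$ lie in $HC$.

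The group $C^0$ is a torus, and $C$ permutes its weight spaces. So the $n!$-th powers of $C$ centralise $C^0$. The centraliser of $C^0$ in $C$ is the product of $C^0$ and a finite group. By Jordan's theorem, the $(n!\,e_0)$-th powers of $C$ therefore lie in an abelian subgroup $C_1$ of $C$.

It follows that the $(n!^2e_0)$-th powers of $\Delta$ lie in the group $HC_1$, in which $C_1$ is central. This group contains $\Delta^e$, so it spans $\mathcal A_V$. Hence $C_1\subset Z(G)$, and
$$\Delta^e\subset HZ.$$

Up to conjugacy, $\mathrm{GL}_n$ has only finitely many connected semisimple subgroups. So there is $b_0=b_0(g)$ with the following property: if $HZ$ has smaller rank than $G$, then a maximal torus of $HZ$, conjugated into that of $G$, is killed by a nontrivial $\chi^a$ with $\max|a_i|\le b_0$. Since $\gamma_0^e\in HZ$, this would contradict $F(\gamma_0)\neq0$ as soon as $b\ge eb_0$.

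The connected reductive group $HZ$ thus has the same rank and the same commutant as $G$. It is then equal to $G$, by the theorem of Borel and de Siebenthal (see [Wi, Lemme 7]). So $H=G'$. The $e$-th powers are dense in $\overline\Delta{}^0$, so the closure of $\Delta^e$ contains $G'$.

The irreducible constituents of $W$ therefore stay irreducible under $\Delta^e$. Suppose that two non-isomorphic constituents become isomorphic under $\Delta^e$. By Schur's lemma for $G'$, they differ by a nontrivial character $\psi$ of $G$ with $\psi(\gamma_0^e)=1$. There are only finitely many possible $\psi$, so this is excluded by taking $b$ large enough. Burnside's theorem concludes the proof. ∎

We now fix these values of $e$ and $b$.

### 6.2. The inequality between valuations

**Proposition 6.2.** *There are integers $t,\kappa\ge1$, depending only on $g$, such that for every $\ell$ and every $\gamma_0\in\Gamma_\ell$,*
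$$\delta_W(\Gamma_\ell^e)\le v_\ell(t)+\kappa\big(\delta_V(\Gamma_\ell^e)+v_\ell(F(\gamma_0))\big).$$

*Proof.* It is enough to treat one pair $(G,W)$ from our finite list. Put $N=N_V$. We work on the affine $\mathbf Q$-variety $G^{N+1}$, with coordinates $\gamma_0,\dots,\gamma_N$, on which $G$ acts by simultaneous conjugation.

Let $\mathcal G$ be the set of functions $\mathrm{Gr}_W(x_1,\dots,x_{N_W})$, where each $x_i$ is a product of $e$-th powers of words in the $\gamma_j^{\pm1}$. For each of the finitely many tuples $w=(w_1,\dots,w_N)$ of words of length at most $N$ in $\gamma_1^e,\dots,\gamma_N^e$, put
$$f_w=F(\gamma_0)\,\mathrm{Gr}_V(w_1,\dots,w_N).$$
All these functions are invariant. By Lemma 6.1, $f_w$ vanishes at every common zero of $\mathcal G$. The Nullstellensatz gives identities
$$f_w^\kappa=\sum_jh_{w,j}\,g_{w,j},\qquad g_{w,j}\in\mathcal G,\quad h_{w,j}\in\mathbf Q[G^{N+1}].\tag{5}$$
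Applying the Reynolds operator, we may take the $h_{w,j}$ to be invariant.

By a theorem of Vinberg [Vi], the ring $\mathbf Q[G^{N+1}]^G$ is integral over the $\mathbf Q$-algebra generated by the traces on $V$ of the words in the $\gamma_j^{\pm1}$. Clearing denominators, we find an integer $t\ge1$ such that all the $th_{w,j}$ are integral over the $\mathbf Z$-algebra generated by these traces.

Now suppose that $G_\ell$ is conjugate to $G$ over $\overline{\mathbf Q}_\ell$. Let $R$ be the span of $\Gamma_\ell^e$ in $\mathrm{End}(V_\ell)$. The algebra $R/\ell R$ has dimension $N$ and is generated by $e$-th powers of elements of $\Gamma_\ell$. So it is generated by $N$ of them, say $\gamma_1^e,\dots,\gamma_N^e$, and it is spanned by the words of length at most $N$ in these. By Nakayama's lemma, some tuple $w$ is a basis of $R$.

Evaluate (5) at the point of $G^{N+1}(\overline{\mathbf Q}_\ell)$ given by $(\gamma_0,\dots,\gamma_N)$. All traces of words lie in $\mathbf Z_\ell$, so $v_\ell(th_{w,j})\ge0$. Moreover
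$$v_\ell(g_{w,j})\ge\delta_W(\Gamma_\ell^e),\qquad v_\ell(f_w)=v_\ell(F(\gamma_0))+\delta_V(\Gamma_\ell^e).$$
The inequality follows. ∎

### 6.3. Conclusion

Let $S$ be a finite set of primes with $\delta_W(\Gamma_\ell^e)>0$. Let $s$ be their product, and put $P=\prod_{\ell\in S}\ell^{\delta_W(\Gamma_\ell^e)}$, so that $s\le P$.

By Lemma 2.2, there is an extension of $k$ of degree at most $c^{|S|}$ whose $\ell$-adic image lies in $\Gamma_\ell^e$ for every $\ell\in S$. Proposition 3.1, applied over this extension, gives
$$\prod_{\ell\in S}\ell^{\delta_V(\Gamma_\ell^e)}\le(2^{|S|}\Lambda)^c.$$
Apply Proposition 6.2 at each $\ell\in S$, with the element provided by Proposition 5.2. We get
$$P\le(2^{|S|}\Lambda\log3s)^c.$$
For every $\eta>0$ we have $2^{|S|}\log3s=O_\eta(s^\eta)$. Hence $P\le\Lambda^cs^{1/2}\le\Lambda^cP^{1/2}$. So $P\le\Lambda^c$, whatever the set $S$. This proves Theorem 4.1. ∎

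## 7. Galois images

### 7.1. Tate classes

We prove Theorem 1.2. Let $H=H^{2i}(A_{\bar k},\mathbf Z_\ell(i))$, let $W$ be the corresponding representation in (4), and put $\delta=\delta_W(\Gamma_\ell)$. The cohomology of $A$ is torsion-free, so an invariant class $x$ modulo $\ell^j$ lifts to some $\tilde x\in H$.

By (1), the element $\ell^\delta\varepsilon_0$ lies in the span of $\Gamma_\ell$. Its augmentation is $\ell^\delta$. So $\ell^\delta\varepsilon_0\tilde x$ is an invariant element of $H$ that reduces to $\ell^\delta x$. We take for $m$ the product of the $\ell^\delta$ over all $\ell$ and all $i\le g$. It is at most $\Lambda^c$ by Theorem 4.1. ∎

### 7.2. Logarithms

Fix $\ell$ and put $M=\mathrm{End}(T_\ell)$. Let $\mathfrak g=\mathrm{Lie}\,G'_\ell=\bigoplus_{i\ge1}\mathfrak g_i$ be the decomposition into $\mathbf Q_\ell$-simple ideals. The $\mathfrak g_i$ are nontrivial, irreducible and pairwise non-isomorphic representations of $G_\ell$. Let $\varepsilon_i$ be the corresponding central idempotents of $\mathcal A_{\mathrm{End}}$. On $\mathrm{Lie}\,G_\ell$, the idempotent $\varepsilon_i$ is the projection onto $\mathfrak g_i$, and $\varepsilon_0$ is the projection onto the centre.

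Put $\mathfrak l=\mathfrak g\cap M$ and $\mathfrak l_i=\mathfrak g_i\cap M$. Let $a\ge1$, with $a\geq 2$ if $\ell=2$. Then
$$U'(\ell^a):=U'_\ell\cap(1+\ell^aM)=\exp(\ell^a\mathfrak l).$$
For $X,Y\in\mathrm{Lie}\,G_\ell\cap\ell^aM$, the Campbell–Hausdorff formula gives
$$\log(e^Xe^Y)-X-Y\in\tfrac12\ell^{2a}\mathfrak l.\tag{6}$$
For a closed subgroup $\Delta$ of $U_\ell\cap(1+\ell^aM)$, let $\mathcal L(\Delta)$ be the $\mathbf Z_\ell$-span of $\log\Delta$.

**Lemma 7.1.** *If $\mathcal L(\Delta)\supset\ell^j\mathfrak l$ with $j\ge a$, then $\Delta\supset U'(\ell^{2j-a})$.*

*Proof.* Let $Y\in\ell^r\mathfrak l$ with $r\ge2j-a$. Write $Y=\sum b_i\log\gamma_i$ with $\gamma_i\in\Delta$ and $b_i\in\ell^{r-j}\mathbf Z_\ell$. Each term lies in $\ell^{r-j+a}M$. By (6), the logarithm of $\prod\gamma_i^{b_i}$ lies in $Y+\ell^{r+1}\mathfrak l$. So $U'(\ell^r)\subset\Delta\cdot U'(\ell^{r+1})$. We iterate, and use that $\Delta$ is closed. ∎

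We write $N_\ell$ for the group of elements of $\Gamma$ whose components outside $\ell$ are trivial. It is a closed normal subgroup of $\Gamma_\ell$, and $\Gamma$ contains $\prod N_\ell$.

### 7.3. Good primes

We use two facts on finite groups, both valid for $\ell>c$.

* (Nori [No, Theorems A and B].) Let $H$ be a subgroup of $\mathrm{GL}_n(\mathbf F_\ell)$. Let $H^+$ be the subgroup generated by its unipotent elements, and let $\mathfrak s$ be the span of their logarithms. Then $\mathfrak s$ is the Lie algebra of a connected algebraic group $\mathbf S$, which depends only on $\mathfrak s$, and $H^+=\mathbf S(\mathbf F_\ell)^+$.
* A simple group of Lie type in characteristic $\ell$ is not a subquotient of $\mathrm{GL}_n(\mathbf F_p)$ for $p\ne\ell$. This follows from [LP, Theorem 0.2], because a large simple group of Lie type determines its characteristic; see also [Se3].

Call $\ell$ *good* if these two facts hold, $\ell>\max(2n,7)$, and $\delta_{\mathrm{End}}(\Gamma_\ell^e)=0$. By Theorem 4.1, the product $m_0$ of the other primes is at most $\Lambda^c$.

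**Proposition 7.2.** *If $\ell$ is good, then $U_\ell^+\subset N_\ell$ and $[U'_\ell:U_\ell^+]\le c$.*

*Proof.* A bar denotes reduction modulo $\ell$. Let $R$ be the span of $\Gamma_\ell^e$ in $\mathcal A_{\mathrm{End}}$. By (1), it is a maximal order. So it is also the span of $\Gamma_\ell$, it contains the $\varepsilon_i$, and $\mathfrak l=\bigoplus\mathfrak l_i$. The algebra $R/\ell R$ is semisimple, because its trace form is nondegenerate.

The algebra $\mathcal A_{\mathrm{End}}$ acts on $\mathfrak g_i$ through a matrix algebra of size at least $3$ over a field, and this field is therefore unramified. So the $\bar{\mathfrak l}_i$ are pairwise non-isomorphic simple $R$-modules, and $R$ acts on each of them through a noncommutative algebra.

*Unipotent elements.* Let $u\in\overline{U_\ell}$ be unipotent, with a lift $\gamma\in U_\ell$. Since $\ell>2n$, we have $(\gamma-1)^\ell\equiv0\bmod\ell^2$. The binomial formula gives
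$$\gamma^\ell\equiv1+\ell\log u\pmod{\ell^2}.\tag{7}$$
So $\log u$ is the reduction of $\ell^{-1}\log\gamma^\ell\in\mathrm{Lie}\,G_\ell\cap M$. The nilpotent matrix $\log u$ commutes with $\varepsilon_0\overline M$, so it is orthogonal to $\varepsilon_0\overline M$ for the trace form. This form is perfect on $\varepsilon_0\overline M$, which is an orthogonal direct summand of $\overline M$. Hence $\varepsilon_0\log u=0$, and $\log u\in\bar{\mathfrak l}$.

Let $\mathfrak s\subset\bar{\mathfrak l}$ be the span of the logarithms of the unipotent elements of $\overline{\Gamma_\ell}$. It is an $R$-submodule, so it is the sum of some of the $\bar{\mathfrak l}_i$. Suppose that $[\mathfrak s,\bar{\mathfrak l}_i]=0$ for some $i$. Then these unipotent elements act trivially on $\bar{\mathfrak l}_i$, so $\Gamma_\ell$ acts on it through a group of order prime to $\ell$. By Jordan's theorem, $\Gamma_\ell^e$ acts on it through an abelian group. This is a contradiction.

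Therefore $\mathfrak s=\bar{\mathfrak l}$, and each $\bar{\mathfrak l}_i$ is a perfect Lie algebra. By Nori's theorem, the unipotent elements of $\overline{\Gamma_\ell}$ and those of $\overline{U_\ell}$ generate the same group $\mathbf S(\mathbf F_\ell)^+$. The Lie algebra of the radical of $\mathbf S$ is a solvable $R$-submodule of $\bar{\mathfrak l}$, so it is zero. Thus $\mathbf S$ is semisimple and $\mathbf S(\mathbf F_\ell)^+$ is perfect.

*The inclusion $U_\ell^+\subset\Gamma_\ell$.* Let $\Delta=\Gamma_\ell\cap(1+\ell M)$. The $R$-module $\mathcal L(\Delta)$ contains $(1-\varepsilon_0)\mathcal L(\Delta)$. By (7) and Nakayama's lemma, the latter is $\ell\mathfrak l$. Lemma 7.1 then gives $U'(\ell)\subset\Gamma_\ell$. Since $\mathbf S(\mathbf F_\ell)^+$ is perfect, each of its elements lifts to the commutator subgroup of $\Gamma_\ell$, which lies in $U'_\ell$. Hence $U_\ell^+$ is the inverse image of $\mathbf S(\mathbf F_\ell)^+$ in $U'_\ell$, and it lies in $\Gamma_\ell$.

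*Independence.* The Frattini quotient of $U'(\ell)$ is $\bar{\mathfrak l}$. Its coinvariants under $\mathbf S(\mathbf F_\ell)^+$ vanish, since they form a quotient $R$-module and this group acts nontrivially on each $\bar{\mathfrak l}_i$. So $U_\ell^+$ has no nontrivial abelian quotient, and its finite simple quotients are of Lie type in characteristic $\ell$.

Now $\Gamma_\ell/N_\ell$ is a quotient of a closed subgroup of $\prod_{p\ne\ell}\mathrm{GL}_n(\mathbf Z_p)$. Each of its nonabelian simple subquotients is therefore a subquotient of some $\mathrm{GL}_n(\mathbf F_p)$ with $p\neq\ell$. By the second fact above, the image of $U_\ell^+$ in $\Gamma_\ell/N_\ell$ is trivial.

*The index.* Let $u\in U'_\ell$. Its reduction normalises $\mathbf S$. The outer automorphism group of $\mathbf S$ has order at most $c$, and the image of $\mathbf S(\mathbf F_\ell)^+$ has index at most $c$ in $\mathbf S^{\mathrm{ad}}(\mathbf F_\ell)$. So a bounded power of $u$ is congruent modulo $U_\ell^+$ to an element $z$ that acts trivially on $\bar{\mathfrak l}$. Removing its pro-$\ell$ part, we may assume that $z$ has finite order prime to $\ell$. Then $z$ acts trivially on $\mathfrak l$, so it lies in the centre of $G'_\ell$, which has order at most $c$. Thus $U'_\ell/U_\ell^+$ has exponent at most $c$, and Lemma 2.2 bounds its order. ∎

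### 7.4. The other primes

**Lemma 7.3.** *Let $\Delta$ be a closed Zariski dense subgroup of $U_\ell\cap(1+\ell^2M)$, and put $\delta=\delta_{\mathrm{End}}(\Delta)$. Then the closed commutator subgroup $\Delta'$ contains $U'(\ell^{20\delta+8})$.*

*Proof.* Let $R$ be the span of $\Delta$ in $\mathcal A_{\mathrm{End}}$, let $I$ be its augmentation ideal, and let $\mathcal O\supset R$ be a maximal order. By (1), $\ell^\delta\varepsilon_i\in I$ for $i\ge1$. The module $\mathcal L=\mathcal L(\Delta)$ is stable under $R$.

The $\mathcal O$-lattices in the simple module $\mathfrak g_i$ are totally ordered by inclusion. So $\mathcal O\varepsilon_i\mathcal L$ either contains $\ell^{2\delta+2}\mathcal O\mathfrak l_i$ or is contained in it. In the second case, (1) gives $\varepsilon_i\log\gamma\in\ell^{\delta+2}\mathfrak l_i$ for all $\gamma\in\Delta$. Then $\Delta$ acts trivially on $\mathfrak l_i/\ell^{\delta+2}\mathfrak l_i$, so $I$ kills this quotient. That is impossible, because $\ell^\delta\varepsilon_i$ acts on it as $\ell^\delta$.

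We are thus in the first case, and (1) gives $\mathcal L\supset\ell^{3\delta+2}\mathfrak l_i$. Since $\ell^\delta\mathfrak l\subset\bigoplus\mathfrak l_i$ and $\ell^\delta\varepsilon_i\in I$, we obtain
$$I\mathcal L\supset\ell^j\mathfrak l,\qquad j=5\delta+2.$$
For $x,\gamma\in\Delta$, formula (6) gives
$$\log\big(x\gamma^{\ell^j}x^{-1}\gamma^{-\ell^j}\big)\equiv\ell^j(\mathrm{Ad}\,x-1)\log\gamma\pmod{\ell^{2j+3}\mathfrak l}.$$
So $\mathcal L(\Delta')+\ell^{2j+3}\mathfrak l$ contains $\ell^jI\mathcal L$, and hence $\ell^{2j}\mathfrak l$. By Nakayama's lemma, $\mathcal L(\Delta')\supset\ell^{2j}\mathfrak l$. Lemma 7.1 gives $\Delta'\supset U'(\ell^{4j})$. ∎

Let $\Gamma^*\subset\Gamma$ be the Galois image over $k(A[m_0^2])$. This field has degree at most $\Lambda^c$. Put $\Delta_\ell=(\Gamma_\ell^*)^e$ and $\delta_\ell=\delta_{\mathrm{End}}(\Delta_\ell)$. By Theorem 4.1, applied over this field, the integer
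$$m=\prod_{\ell\mid m_0}\ell^{20\delta_\ell+8}$$
is at most $\Lambda^c$.

Let $\ell$ divide $m_0$. Since $\Gamma^*_\ell$ is a pro-$\ell$ group, a Sylow pro-$\ell$ subgroup $\Pi$ of $\Gamma^*$ maps onto it. For $p\ne\ell$, the image of $\Pi$ in $\mathrm{GL}_n(\mathbf Z_p)$ is finite, so the image of $\Pi^e$ is abelian by Jordan's theorem. The closed commutator subgroup of $\Pi^e$ therefore lies in $N_\ell$. It maps onto $\Delta'_\ell$. By Lemma 7.3, $N_\ell\supset U'(\ell^{v_\ell(m)})$.

Together with Proposition 7.2, this proves the first assertion of Theorem 1.1.

### 7.5. The centre

Let $C$ be the centre of $\mathrm{End}(A)\otimes\mathbf Q$. The determinant over $C$ defines a homomorphism $\det_C$ from $G_\ell$ to the torus $\mathrm{Res}_{C/\mathbf Q}\mathbf G_m$ over $\mathbf Q_\ell$. By Faltings's theorem, the centre of $G_\ell$ lies in this torus. So $G'_\ell$ has index at most $c$ in the kernel of $\det_C$.

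Let $U_\ell^1$ be the kernel of $\det_C$ on $U_\ell$. By §§7.3 and 7.4,
$$\Big[\prod_{\ell\in S}U_\ell^1:\ \Gamma_S\cap\prod_{\ell\in S}U_\ell^1\Big]\le c^{|S|}m^{n^2}.\tag{8}$$

It remains to study $\det_C\Gamma$. The Galois action on the determinant comes from an algebraic Hecke character (see [Ri, Ch. II] and [Se4]). This means the following, for a suitable normalisation of the Artin map. There are a homomorphism of tori $r:\mathrm{Res}_{k/\mathbf Q}\mathbf G_m\to\mathrm{Res}_{C/\mathbf Q}\mathbf G_m$ and a homomorphism $\epsilon:\mathbf A_k^\times\to C^\times$ with open kernel, such that an idele $y$ acts by $\epsilon(y)r(y_{\mathrm f})^{-1}$. The exponents $r(\sigma,\tau)$, for complex embeddings $\sigma$ of $k$ and $\tau$ of $C$, are integers between $0$ and $n$. On each simple factor of $C$, the sum $r(\sigma,\tau)+r(\bar\sigma,\tau)$ is constant, and all the complex absolute values of $\epsilon(y)$ are equal. The image $\mathbf T$ of $r$ satisfies $\mathbf T_{\mathbf Q_\ell}=\det_CG_\ell$. Let $\mathbf T_\ell^{\mathrm c}$ be the maximal compact subgroup of $\mathbf T(\mathbf Q_\ell)$.

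**Lemma 7.4.** *There is an integer $w$ with $1\le w\le c$ such that $\det_C\Gamma$ contains a subgroup of index at most $D$ of $\prod_\ell(\mathbf T_\ell^{\mathrm c})^w$.*

*Proof.* The matrix $(r(\sigma,\tau))$ has at most $c$ distinct rows, and the map sending $\sigma$ to its row is Galois equivariant. So $r=r'\circ\mathrm N_{k/E}$ for a subfield $E$ of $k$ of degree at most $c$. The composite of the transpose of $r'$ with $r'$ induces an isogeny of $\mathbf T$ of degree at most $c$. So multiplication by some $w_1\le c$ on $\mathbf T$ factors through $r'$. It follows that $r'(\widehat{\mathcal O}_E^\times)\supset\prod(\mathbf T_\ell^{\mathrm c})^{w_1}$.

By class field theory, the units $u\in\widehat{\mathcal O}_E^\times$ of the form $x\,\mathrm N_{k/E}(y)$, with $x\in E^\times$ and $y\in\mathbf A_k^\times$, form a subgroup of index at most $D$. For such a $u$, the idele $y$ acts by $\zeta\,r'(u)^{-1}$, where $\zeta=\epsilon(y)r'(x)\in C^\times$. By compactness, $\zeta$ is a unit. Its complex absolute values are equal on each factor of $C$. So $\zeta$ is a root of unity, of order dividing some $w_2\le c$. Hence $r'(u)^{w_2}\in\det_C\Gamma$, and we take $w=w_1w_2$. ∎

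The abelian group $\mathbf T_\ell^{\mathrm c}$ is topologically generated by $2n$ elements, so its $w$-th powers have index at most $c$. Thus $[\det_CU_S:\det_C\Gamma_S]\le c^{|S|}D$. With (8), this completes the proof of Theorem 1.1. ∎

### 7.6. Torsion points and homotheties

We prove Corollary 1.3. Let $S$ be the set of prime factors of $N$. The group $U_S$ contains the homotheties, so the orbit under $U_S$ of a point of order $N$ has at least $\varphi(N)\ge2^{-\omega(N)}N$ elements. Passing to a subgroup divides the size of an orbit by at most the index. So (1) follows from Theorem 1.1.

For (2), Lemma 7.4 gives an integer $a_1\le cD$ with the following property: for each $\lambda\in\widehat{\mathbf Z}^\times$, there is $\gamma\in\Gamma$ such that $u=\gamma^{-1}\lambda^{a_1}$ lies in $\prod U_\ell^1$. By Proposition 7.2, there is an integer $a_2\le c$ such that the components of $u^{a_2}$ lie in $U'_\ell$ for all $\ell$, and in $U_\ell^+$ for good $\ell$. Put $a_3=|\mathrm{GL}_n(\mathbf Z/m)|$. Then $u^{a_2a_3}$ lies in $\prod U_\ell^+$ and is congruent to $1$ modulo $m$, so it lies in $\Gamma$. Since $\lambda$ is central, $\lambda^{a_1a_2a_3}\in\Gamma$. ∎

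## 8. Appendix

We derive from Theorem Q, by the standard method, the form of Chebotarev's theorem used in §5.

**Proposition 8.1.** *There is an absolute constant $c_0$ with the following property. Let $L/K$ be a Galois extension of number fields, let $\phi\in\mathrm{Gal}(L/K)$, and let $s\ge1$ be an integer. Put*
$$Q=1+[L:\mathbf Q]+\log|\mathrm{disc}\,L|+\log s.$$
*Then $\phi$ is a Frobenius element at some prime of $K$ that is unramified in $L$, does not divide $s$, and has norm at most $Q^{c_0}$.*

*Proof.* Let $E$ be the fixed field of $\phi$, and let $d\le Q$ be the order of $\phi$. Fix $\eta$ with $\max(\theta,1/2)<\eta<1$. All implied constants below are absolute.

Let $\chi$ be a character of $\mathrm{Gal}(L/E)$, viewed as a primitive Hecke character. The conductor of its $L$-function is at most $|\mathrm{disc}\,L|$. The partial fraction expansion and the local count of zeros [IK, Proposition 5.7], together with Theorem Q, give
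$$\frac{L'}{L}(\eta+it,\chi)\ll Q\log(2+|t|).$$
Integrate $-\frac{L'}L(z,\chi)\,x^z$ against Euler's gamma function, and move the contour to $\mathrm{Re}\,z=\eta$. For $x\ge2$ we get
$$\sum_{\mathfrak P,\ j\ge1}\chi(\mathfrak P)^j\log\mathrm N\mathfrak P\;e^{-\mathrm N\mathfrak P^j/x}=\mathbf 1_{\chi=1}\,x+O(Qx^\eta),$$
where $\mathfrak P$ runs over the primes of $E$. Multiply by $\bar\chi(\phi)/d$ and sum over $\chi$. The result is $x/d+O(Qx^\eta)$.

In this sum, the terms for which $\mathrm N\mathfrak P^j$ is not a prime number contribute $O(Qx^{1/2})$. Those with $\mathrm N\mathfrak P^j>x^2$ contribute $O(Q)$. The remaining terms with $\mathfrak P$ dividing $s\,\mathrm{disc}\,L$ contribute $O(Q^2)$.

So if $x$ is a large enough absolute power of $Q$, there is a prime $\mathfrak P$ of degree one and norm at most $x^2$, not dividing $s\,\mathrm{disc}\,L$, whose Frobenius element is $\phi$. The prime of $K$ below $\mathfrak P$ has the required properties. ∎
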